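\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\def\UU{\mathcal{U}}
\def\tB{\tilde B}
\def\lcm{\operatorname{lcm}}

\begin{document}

\title[Positivity of quantum theta bases]
{Positivity of quantum theta bases for skew-symmetrizable cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

Quantum cluster algebras were defined by A.~Berenstein and A.~Zelevinsky \cite{bz} as deformations of the cluster algebras of \cite{fz}, with the aim of reaching a general notion of canonical basis. Such a basis should contain the cluster monomials. According to the conjectures of \cite{fg}, its Laurent coefficients and its structure constants should also be \emph{positive}, that is, should lie in $\ZZ_{\geq 0}[q^{\pm 1/2}]$. For $q=1$ these properties hold for the theta functions of \cite{ghkk}. B.~Davison and T.~Mandel \cite{dman} proved them for quantum theta functions when the exchange matrix $B$ is skew-symmetric.

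When $B$ is only skew-symmetrizable, quantum theta functions can have negative coefficients \cite{llrz1,cfm}; see also \cite{nak}. K.~Lee, L.~Li, D.~Rupel and A.~Zelevinsky \cite{llrz1} conjectured that in rank two this does not happen if one of the two symmetrizers divides the other. In this paper we prove their conjecture, as a special case of a positivity theorem in arbitrary rank.

Let $d_1,\dots,d_n$ be the symmetrizers of $B=(b_{ij})$. Suppose that they are totally ordered by divisibility, and that one of the following conditions holds:
\begin{enumerate}
\item[(a)] the ratio $\max d_i/\min d_i$ is a power of a prime;
\item[(b)] this ratio is a product of two distinct primes;
\item[(c)] $\max d_i$ divides all the numbers $d_ib_{ij}$.
\end{enumerate}
Our main result (Theorem~\ref{th:main}) is that \emph{all Laurent coefficients and all structure constants of the quantum theta functions are then positive}. Condition (a) covers the quantum double Bruhat cells of all simple groups. Condition (c) allows an arbitrary ratio, and it covers rank two. Some divisibility assumption is needed: positivity fails whenever $b_{ij}\neq 0$ and neither of $d_i,d_j$ divides the other (Proposition~\ref{pr:negative}).

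For cluster monomials, Laurent positivity is expected with no restriction on $B$. It was proved for skew-symmetric $B$ in \cite{dav}, in rank two in \cite{rupel}, in rank three in \cite{tang}, and for unpunctured orbifolds in \cite{huang}. We deduce it under a hypothesis weaker than the one above, which allows incomparable symmetrizers involving any number of primes (Theorem~\ref{th:laurent}). We do not prove it for every $B$. Nor do we decide whether Theorem~\ref{th:main} holds for every chain of symmetrizers.

Here is the idea of the proof. A wall of a quantum scattering diagram carries quantum dilogarithms with various parameters $q^\ell$; we call $\ell$ the \emph{level}. As in \cite{ghkk,dman}, everything reduces to the collision of two walls. A dilogarithm of level $\ell$ is a product of $a$ dilogarithms of level $a\ell$, so the two walls can be brought to a common level, where the theory of ordinary quivers applies. The difficulty is that the outgoing walls must then be brought back to a lower level. We show that their multiplicities are Schur positive functions of the $a$ factors, and lower the level by using the unimodality of principal specializations. In case (b), incomparable levels appear and collide with each other. The negative terms that this could produce are absorbed by an extra $q$-integer factor, which we show to persist through all collisions.

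Section~\ref{sec:scattering} recalls quantum scattering diagrams and states the main theorem. Section~\ref{sec:schur} contains the lemmas on principal specializations. The core of the argument is Section~\ref{sec:collisions}, where we find families of wall functions that are closed under collisions (Proposition~\ref{pr:closed}). The proof of the main theorem is completed in Section~\ref{sec:walls}.

In Section~\ref{sec:bases} we obtain positive bases of quantum upper cluster algebras (Theorem~\ref{th:basis}), and apply them to double Bruhat cells and to the conjecture of \cite{llrz1} (Corollaries~\ref{cor:bruhat} and~\ref{cor:greedy}). Section~\ref{sec:monomials} treats cluster monomials. The Schur positivity used in Section~\ref{sec:collisions} is derived from a theorem of Davison and Meinhardt \cite{dmein} in the appendix, Section~\ref{sec:appendix}.

\section{Quantum scattering diagrams}
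\label{sec:scattering}

\subsection{Wall functions}
Fix a compatible pair $(\Lambda,\tB)$ in the sense of \cite{bz}, with exchangeable indices $1,\dots,n$. Thus $\tB$ is an $m\times n$ integer matrix with principal part $B$, the matrix $\Lambda$ is skew-symmetric, and $\tB^T\Lambda=(D\,|\,0)$ with $D=\operatorname{diag}(d_1,\dots,d_n)$. We write
$$v=q^{1/2},\qquad \PP=\ZZ_{\geq 0}[v^{\pm 1}].$$
The quantum torus $\TT$ has a $\ZZ[v^{\pm1}]$-basis $\{X^g: g\in\ZZ^m\}$ with $X^gX^{g'}=v^{\Lambda(g,g')}X^{g+g'}$.

Let $\alpha_1,\dots,\alpha_n$ be the standard basis of $\ZZ^n$. For $\gamma,\gamma'\in\ZZ^n$ and $g\in\RR^m$, set
$$Y^\gamma=X^{\tB\gamma},\qquad \langle\gamma,g\rangle=\sum_{i=1}^n d_i\gamma_ig_i,\qquad \omega(\gamma,\gamma')=\langle\gamma,\tB\gamma'\rangle .$$
Then $\omega(\alpha_i,\alpha_j)=d_ib_{ij}$, and for integral $g$ we have
\begin{equation}
\label{eq:commutation}
Y^\gamma X^g=v^{2\langle\gamma,g\rangle}X^gY^\gamma,\qquad Y^\gamma Y^{\gamma'}=v^{\omega(\gamma,\gamma')}Y^{\gamma+\gamma'}.
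\end{equation}
The number $\delta(\gamma)=\gcd(d_1\gamma_1,\dots,d_n\gamma_n)$ divides $\langle\gamma,g\rangle$ for all $g\in\ZZ^m$. We work with formal series in the $Y^\gamma$, $\gamma\in\ZZ_{\geq0}^n$, and call $\gamma_1+\cdots+\gamma_n$ the \emph{degree} of $Y^\gamma$.

For positive integers $\ell$ and $a$, put
\begin{gather*}
h_\ell=\frac{1}{v^{-\ell}-v^{\ell}}=v^\ell+v^{3\ell}+v^{5\ell}+\cdots,\\
[a]_\ell=v^{\ell(1-a)}+v^{\ell(3-a)}+\cdots+v^{\ell(a-1)},
\end{gather*}
and $[a]=[a]_1$. We will often use the identity
\begin{equation}
\label{eq:refine}
h_\ell=[a]_\ell\,h_{a\ell}.
\end{equation}
Let $h=\sum c_\mu\mu$ be a series of monomials $\mu$ in $v$ and, possibly, other central variables. For nonzero $\gamma\in\ZZ^n_{\geq0}$ we define
$$E^0(h;\gamma)=\prod_\mu(1-\mu Y^\gamma)^{-c_\mu},\qquad E^1(h;\gamma)=\prod_\mu(1+\mu Y^\gamma)^{c_\mu}.$$
The superscript is read modulo $2$, and we call $\gamma$ the \emph{exponent}. If $h^{(j)}$ is obtained from $h$ by raising all variables to the power $j$, then
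\begin{equation}
\label{e:log}
\log E^\varepsilon(h;\gamma)=\sum_{j\geq1}\frac{(-1)^{\varepsilon(j-1)}}{j}\,h^{(j)}\,Y^{j\gamma}.
\end{equation}

\begin{definition}
A \emph{wall function} in direction $\gamma$ is a power series in $Y^\gamma$ over $\QQ(v)$ with constant term $1$. It is \emph{positive} if, up to any given degree, it agrees with a finite product of factors $E^\varepsilon(h;\beta)$, where $\beta$ is a positive multiple of $\gamma$ and $h\in\PP h_\ell$ for some $\ell$ dividing $\delta(\beta)$.
\end{definition}

\begin{lemma}
\label{lem:action}
Let $f$ be a positive wall function in direction $\gamma$. If $\langle\gamma,g\rangle\geq0$, then $f^{-1}X^gf$ has coefficients in $\PP$. If $\langle\gamma,g\rangle\leq0$, then so does $fX^gf^{-1}$.
\end{lemma}

\begin{proof}
We may assume $f=E^\varepsilon(h;\beta)$. Put $s=\langle\beta,g\rangle$. By \eqref{eq:commutation},
$$f^{\mp1}X^gf^{\pm1}=X^g\,E^\varepsilon\bigl(\pm(1-v^{2s})h;\beta\bigr).$$
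Since $\ell$ divides $s$, we have $\pm(1-v^{2s})h_\ell\in\PP$ when $\pm s\geq0$.
\end{proof}

\subsection{Theta functions}
A \emph{wall} is a rational polyhedral cone of codimension one, lying in a hyperplane $\gamma^\perp=\{\theta\in\RR^m:\langle\gamma,\theta\rangle=0\}$ and equipped with a wall function in direction $\gamma$. It is \emph{incoming} if it contains $\tB\gamma$. A \emph{scattering diagram} is a set of walls that is finite up to any given degree. For a generic $\theta\in\gamma^\perp$, let $f_\theta$ be the product of the functions of the walls through $\theta$.

To a generic path we attach the product $F=f_1^{\pm1}f_2^{\pm1}\cdots$ of the wall functions that it meets, in order, with the sign $+$ when $\langle\gamma,\cdot\rangle$ decreases. The \emph{transport} along the path is the map $x\mapsto F^{-1}xF$. A diagram is \emph{consistent} if $F$ depends only on the endpoints. By \cite{ks} and \cite[Section~1]{ghkk}, there is a consistent diagram whose only incoming walls are
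$$\bigl(\alpha_i^\perp,\ E^1(h_{d_i};\alpha_i)\bigr)\qquad(i=1,\dots,n),$$
and its functions $f_\theta$ are uniquely determined. We fix this diagram.

A \emph{broken line} for $g\in\ZZ^m$ is a piecewise linear path that comes from infinity and ends at a generic point $\theta$. Each piece is labeled by a term $cX^{g'}$ and has velocity $-g'$. The first label is $X^g$. The path bends only at walls, and the label after a bend is a term in the transport of the previous label across the wall. The \emph{theta function} $\vartheta_{g,\theta}$ is the sum of the last labels of all these broken lines.

The following properties hold for any consistent diagram; see \cite[Section~2]{mandel}, which builds on \cite{cps,ghkk}.
\begin{enumerate}
\item[(T1)] The transport from $\theta$ to $\theta'$ takes $\vartheta_{g,\theta}$ to $\vartheta_{g,\theta'}$. We write $\vartheta_g$ for $\vartheta_{g,\theta}$ with $\theta_1,\dots,\theta_n>0$.
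\item[(T2)] The product $\vartheta_g\vartheta_{g'}$ is a formal linear combination of theta functions. The coefficient of $\vartheta_{g''}$ in it equals the coefficient of $X^{g''}$ in $\vartheta_{g,\theta}\vartheta_{g',\theta}$, for generic $\theta$ close enough to $g''$.
\end{enumerate}

Let the bar denote the antiautomorphism with $\bar v=v^{-1}$ that fixes every $X^g$. Since $\bar h_\ell=-h_\ell$, the incoming wall functions satisfy $\bar f=f^{-1}$. By uniqueness, so do all the $f_\theta$. Hence transport commutes with the bar, and theta functions are bar-invariant.

\begin{definition}
The pair $(\Lambda,\tB)$ is \emph{admissible} if $d_1,\dots,d_n$ are totally ordered by divisibility and satisfy one of the conditions (a), (b), (c) of Section~\ref{sec:introduction}. A ratio equal to $1$ counts as a prime power.
\end{definition}

\begin{theorem}
\label{th:main}
Suppose that $(\Lambda,\tB)$ is admissible. Then all the wall functions $f_\theta$ are positive. Consequently, all coefficients of all the $\vartheta_{g,\theta}$, and all structure constants of the theta functions, belong to $\PP$.
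\end{theorem}

The second assertion follows from the first by Lemma~\ref{lem:action} and (T2). Indeed, a piece labeled by $cX^{g'}$ crosses $\gamma^\perp$ with $\langle\gamma,\cdot\rangle$ decreasing exactly when $\langle\gamma,g'\rangle>0$. The first assertion is proved in the next three sections.

\section{Principal specializations of Schur functions}
\label{sec:schur}

The positivity in the following lemma comes from unimodality, an idea used by M.~Haiman \cite{haiman} and G.~Andrews \cite{andrews}. We also need the finer information that the summands are long.

\begin{lemma}
\label{lem:intervals}
Let $U=\sum_{a\in A}[a]$, where $A$ is a finite multiset of positive integers. Suppose that $\delta$ divides $\ell$, and that $Uh_\ell/h_\delta$ is a Laurent polynomial. Then $Uh_\ell$ is the sum of an element of $\PP h_1$ and of finitely many terms $[b]h_\delta$ with $b>\ell-\delta$. In particular, $Uh_\ell\in\PP h_\delta$.
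\end{lemma}

\begin{proof}
For $x\in\ZZ/2\ell\ZZ$, let $\varphi(x)$ be the number of $a\in A$ congruent to $x$, minus the number congruent to $-x$. By assumption, $v^{2\ell}-1$ divides $(v^{2\delta}-1)\sum_{a\in A}(v^a-v^{-a})$. Thus $\varphi$ has period $2\delta$.

Each of the following three operations preserves $\varphi$, and subtracts from $U$ an element of $\PP[\ell]$. Since $[\ell]h_\ell=h_1$, we are free to apply them.
\begin{itemize}
\item Remove an element divisible by $\ell$.
\item Remove two elements $a,a'$ with $a+a'$ divisible by $2\ell$, using
$$[a]+[a']=[(a+a')/2]\,\bigl(v^{(a-a')/2}+v^{(a'-a)/2}\bigr).$$
\item Replace $a>2\ell$ by $a-2\ell$, using $[a]=[a-2\ell]+[\ell](v^{a-\ell}+v^{\ell-a})$.
\end{itemize}
When no operation applies, $A$ lies in $(0,2\ell)$ and contains each $x$ with multiplicity $\max(\varphi(x),0)$. So $A$ is a union of progressions $\{x,x+2\delta,\dots,x+2\ell-2\delta\}$ with $0<x<2\delta$. The sum of the $[a]$ over such a progression is $[x+\ell-\delta]\,[\ell/\delta]_\delta$. It remains to apply \eqref{eq:refine}.
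\end{proof}

For $Z\in\PP$, let $s_\lambda(Z)$ be the Schur function evaluated at the monomials of $Z$, taken with their multiplicities.

\begin{lemma}
\label{lem:lowering}
Let $\lambda$ be a partition of $k$.
\begin{enumerate}
\item If $\ell$ divides $a$, then $s_\lambda([a]_c)\,h_{c\ell}\in\PP h_{c\gcd(k,\ell)}$. In particular, if $k$ is prime to $a$, then $s_\lambda([a]_c)\in\PP[a]_c$.
\item If $p$ and $r$ are distinct primes and $\gcd(k,pr)=p$, then
$$s_\lambda([pr])\,h_{pr}\in\PP h_1+\PP[r]h_p.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $c=1$. Put $\delta=\gcd(k,\ell)$. The polynomial $U=s_\lambda([a])$ is the character of a representation of $SL_2$, so it is a sum of terms $[b]$. Suppose that $v^{2\ell}=1$ and $v^{2\delta}\neq1$. Multiplication by $v^2$ then permutes the values of the monomials of $[a]$, so $U=v^{2k}U$. As $v^{2k}\neq1$, we get $U=0$. Thus $Uh_\ell/h_\delta$ is a Laurent polynomial, and Lemma~\ref{lem:intervals} applies.

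(2) Here Lemma~\ref{lem:intervals} produces terms $[b]h_p$ with $b>p(r-1)$. Every such $b$ is a nonnegative integer combination of $p$ and $r$. Cutting $[b]$ into consecutive blocks gives $[b]\in\PP[p]+\PP[r]$, and $[p]h_p=h_1$.
\end{proof}

The next lemma treats division by $[r]$ when there is a remainder. For a prime $r$ and $\varepsilon\in\{0,1\}$, define $\xi=(\xi_1,\dots,\xi_r)\in\CC^r$ by
\begin{equation}
\label{eq:xi}
\prod_s(1-\xi_st)=1-t^r\ \text{ if }\varepsilon=0,\qquad \prod_s(1+\xi_st)=1+t^r\ \text{ if }\varepsilon=1.
\end{equation}
For odd $r$, the $\xi_s$ are the $r$th roots of unity. For $r=2$ they are $\pm1$ or $\pm\sqrt{-1}$, respectively.

\begin{lemma}
\label{lem:remainder}
Suppose that $r$ divides $k$. There is $\kappa\in\{0,2\}$ such that
$$s_\lambda([r])-v^\kappa s_\lambda(\xi)\in\PP[r]$$
for every partition $\lambda$ of $k$.
\end{lemma}

\begin{proof}
Put $U=s_\lambda([r])$, and first let $r$ be odd or $\varepsilon=1$. At every zero of $[r]$, the monomials of $[r]$ take the values $\xi_s$. So, with $c=s_\lambda(\xi)\in\ZZ$, the quotient
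$$Q=(U-c)/[r]=(U-c)(v^{-1}-v)\,h_r$$
is a bar-invariant Laurent polynomial. Since $U$ is a sum of terms $[b]$, the coefficient of $v^j$ in $(U-c)(v^{-1}-v)$ is nonnegative for $j\leq-2$. Hence the coefficient of $v^j$ in $Q$ is nonnegative for $j\leq r-2$, and in particular for $j\leq0$. By symmetry $Q\in\PP$, and we take $\kappa=0$.

Now let $r=2$ and $\varepsilon=0$. Either $U=s_\lambda(\xi)=0$, or $U=[b]$ with $b$ odd. In the second case $s_\lambda(\xi)=(-1)^{k/2}c$, where $c=(-1)^{(b-1)/2}$ is the value of $U$ at $\sqrt{-1}$. If $k/2$ is even, we again take $\kappa=0$. If $k/2$ is odd, we take $\kappa=2$, and must check that $[b]+cv^2\in\PP[2]$. For $c=1$ this element is $([b]-1)+v[2]$. For $c=-1$, removing $v^2$ from $[b]$ leaves two blocks of even length.
\end{proof}

\section{Collisions of two walls}
\label{sec:collisions}

We start from the following formula for two walls of the same level. Its proof is in Section~\ref{sec:appendix}.

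\begin{proposition}
\label{pr:two-walls}
Suppose that $\omega(\gamma,\gamma')=-w\ell$ for positive integers $w$ and $\ell$. Let $z=(z_1,\dots,z_a)$ and $z'=(z'_1,\dots,z'_{a'})$ be central variables. Then
\begin{multline}
\label{eq:two-walls}
E^\varepsilon\bigl((z_1+\cdots+z_a)h_\ell;\gamma\bigr)\;E^{\varepsilon'}\bigl((z'_1+\cdots+z'_{a'})h_\ell;\gamma'\bigr)\\
=\prod_{(k,k')}E^{wkk'+\varepsilon k+\varepsilon'k'}\bigl(W_{k,k'}(z,z')\,h_\ell;\,k\gamma+k'\gamma'\bigr).
\end{multline}
The product is over the nonzero $(k,k')\in\ZZ_{\geq0}^2$, in increasing order of $k/k'$. Each $W_{k,k'}$ is a $\PP$-linear combination of products $s_\lambda(z)s_\mu(z')$ with $|\lambda|=k$ and $|\mu|=k'$. The factors with $kk'=0$ are the two factors on the left.
\end{proposition}

Assume now that $(\Lambda,\tB)$ is admissible. The wall functions involve only the $Y^\gamma$, and $\min d_i$ divides both $\omega$ and all the $d_i$. Taking $v^{\min d_i}$ as the new variable, we may therefore assume that $\min d_i=1$. Put $d=\max d_i$. In case (b) we write $d=pr$, naming the two primes so that every $d_i$ belongs to $\{1,r,pr\}$.

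\begin{definition}
\label{def:basic}
In cases (a) and (b), set $u_\ell=h_\ell$ for every divisor $\ell$ of $d$, with one exception: in case (b),
$$u_p=[r]\,h_p .$$
A \emph{basic factor} of level $\ell$ is a series $E^\varepsilon(v^su_\ell;\gamma)$, where $s\in\ZZ$ and $\ell$ divides $\delta(\gamma)$.

In case (c), a \emph{basic factor} is a series
$$E^\varepsilon\Bigl(v^s\,h_d\prod_{i=1}^n s_{\lambda^i}\bigl([d/d_i]_{d_i}\bigr);\ \gamma\Bigr),\qquad s\in\ZZ,\quad|\lambda^i|=\gamma_i .$$
\end{definition}

\begin{proposition}
\label{pr:closed}
\begin{enumerate}
\item Basic factors are positive, and the incoming wall functions $E^1(h_{d_i};\alpha_i)$ are basic.
\item Let $f$ and $f'$ be basic factors with exponents $\gamma$ and $\gamma'$, where $\omega(\gamma,\gamma')<0$. Then $ff'=f'\,\Pi\,f$, where $\Pi$ is a product of basic factors with exponents $k\gamma+k'\gamma'$ $(k,k'\geq1)$, in increasing order of $k/k'$.
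\end{enumerate}
\end{proposition}

\begin{proof}
We may ignore the powers $v^s$ in $f$ and $f'$, since they can be absorbed into $Y^\gamma$ and $Y^{\gamma'}$.

\smallskip\noindent\emph{Case} (c). The incoming functions are basic by \eqref{eq:refine}. For positivity, start from $h_d$ and multiply by the Schur functions one at a time, in decreasing order of $d_i$. Before the $i$th function is used, the product lies in $\PP h_\ell$ for some $\ell$ with $d_i\mid\ell\mid d$. By Lemma~\ref{lem:lowering}(1), afterwards it lies in $\PP h_{\gcd(d_i\gamma_i,\ell)}$. The new level is a multiple of $d_i$, and hence of the next symmetrizer. The final level divides $\delta(\gamma)$, which proves (1).

For (2), note that $d$ divides $\omega(\gamma,\gamma')$. Apply Proposition~\ref{pr:two-walls} with $\ell=d$. Substitute for $z$ and $z'$ the weights of the irreducible representations of $\prod_iGL_{d/d_i}$ that define $f$ and $f'$. Then $W_{k,k'}$ becomes a $\PP$-linear combination of irreducible polynomial characters, of degree $k\gamma_i+k'\gamma'_i$ in the $i$th group. Their principal specializations give basic factors.

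\smallskip\noindent\emph{Cases} (a) \emph{and} (b). Part (1) is clear. For (2), let $f$ and $f'$ have levels $\ell$ and $\ell'$. Then $L=\lcm(\ell,\ell')$ divides $\omega(\gamma,\gamma')$. Write $u_\ell=Zh_L$ and $u_{\ell'}=Z'h_L$ with $Z,Z'\in\PP$. Apply Proposition~\ref{pr:two-walls} at level $L$, substituting the monomials of $Z$ and $Z'$ for $z$ and $z'$. Fix $k,k'\geq1$, and put $W=W_{k,k'}(Z,Z')$. Since $\gcd(k\ell,k'\ell')$ divides $\delta(k\gamma+k'\gamma')$, it suffices to show that
\begin{equation}
\label{eq:goal}
Wh_L\ \in\ \sum_{\ell''\,\mid\,\gcd(k\ell,\,k'\ell',\,d)}\PP u_{\ell''}.
\end{equation}
The argument is symmetric in $f$ and $f'$. We use Lemma~\ref{lem:lowering}, together with the fact that $s_\lambda(Z_1Z_2)$ is a sum of products $s_\mu(Z_1)s_\nu(Z_2)$ with $|\mu|=|\nu|=|\lambda|$.

Suppose first that we are in case (a), or in case (b) with $\ell,\ell'\neq p$. We may assume that $\ell$ divides $\ell'$. Then $Z=[\ell'/\ell]_\ell$, and so $Wh_L\in\PP h_{\gcd(k\ell,\ell')}$. This gives \eqref{eq:goal}, unless we are in case (b) and $\gcd(k\ell,\ell')=p$. The latter forces $\ell=1$ and $\ell'=pr$, and then Lemma~\ref{lem:lowering}(2) gives \eqref{eq:goal}.

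From now on we are in case (b), with $\ell=p$. If $pr$ divides both $k\ell$ and $k'\ell'$, then \eqref{eq:goal} holds because $h_L\in\PP h_{pr}$. Assume that it does not.

\begin{itemize}
\item Let $\ell'=p$. Then $Z=Z'=[r]$, and one of $k,k'$ is prime to $r$. So $Wh_p\in\PP u_p$.

\item Let $\ell'=pr$. Then $r\nmid k$ and $Z=[r][r]_p$. So $W\in\PP[r][r]_p$, and $Wh_{pr}\in\PP u_p$.

\item Let $\ell'=r$. Then $Z=[r][r]_p$ and $Z'=[p]_r$. If $r\nmid k$ and $p\mid k'$, then $Wh_{pr}\in\PP u_p$ as before. If $r\mid k$ and $p\nmid k'$, then $W\in\PP[p]_r$, and $Wh_{pr}\in\PP u_r$. If $r\nmid k$ and $p\nmid k'$, then $W\in\PP[r][p]_r=\PP[pr]$, and $Wh_{pr}\in\PP u_1$.

\item Let $\ell'=1$. Then $Z=[r]$ and $Z'=[p]$. If $p\nmid k'$, then $Wh_p\in\PP u_1$. If $p\mid k'$ and $r\nmid k$, then $Wh_p\in\PP u_p$.
\end{itemize}

One situation remains:
\begin{equation}
\label{eq:last}
\ell=p,\qquad\ell'=1,\qquad r\mid k,\qquad\gcd(k',pr)=p.
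\end{equation}
Here $W$ need not be divisible by $[r]$. We identify the remainder with the outcome of a different collision.

Let $\varepsilon$ be the superscript of $f$, and define $\xi$ by \eqref{eq:xi}. In \eqref{eq:two-walls}, taken at level $p$, specialize $z$ to $\xi$, and $z'$ to the monomials of $[p]$. The left side becomes
$$E^\varepsilon(h_{pr};r\gamma)\;E^{\varepsilon'}(h_1;\gamma').$$
Since $h_1=[pr]h_{pr}$, we can also expand this product by Proposition~\ref{pr:two-walls} at level $pr$, with the same $w$. Let $W'_{j,k'}$ be the resulting polynomials, attached to the exponents $jr\gamma+k'\gamma'$. They are $\PP$-linear combinations of the $s_\mu([pr])$ with $|\mu|=k'$. We claim that
\begin{equation}
\label{eq:fold}
W_{k,k'}(\xi,[p])\,h_p=W'_{k/r,k'}\,h_{pr}\qquad\text{whenever }r\mid k\text{ and }r\nmid k'.
\end{equation}

Indeed, a factorization ordered by $k/k'$ is unique. So the two expansions have the same factor on the ray through $k\gamma+k'\gamma'$. Compare the coefficients of $Y^{k\gamma+k'\gamma'}$ in the logarithms, using \eqref{e:log}. Both are sums over the common divisors $j$ of $k$ and $k'$. Such a $j$ is prime to $r$, so $(\xi_1^j,\dots,\xi_r^j)$ is a permutation of $\xi$, and $r$ divides $k/j$. The signs in the two sums agree: if $r$ is odd, corresponding superscripts have the same parity, and if $r=2$, then $j$ is odd. By induction on $k'$, the terms with $j>1$ are equal. This proves \eqref{eq:fold}.

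Under \eqref{eq:last}, Lemma~\ref{lem:remainder} and \eqref{eq:fold} give
$$Wh_p\ \in\ \PP[r]h_p+v^\kappa\,W'_{k/r,k'}\,h_{pr}.$$
By Lemma~\ref{lem:lowering}(2), the last term lies in $\PP u_1+\PP u_p$. This proves \eqref{eq:goal}.
\end{proof}

\begin{example}
Take $p=2$, $r=3$, $w=\varepsilon=\varepsilon'=1$ and $(k,k')=(3,2)$ in \eqref{eq:last}. Then
$$W=2v^{-4}+3v^{-2}+4+3v^2+2v^4=[3]^2+[5].$$
The remainder $[5]$ is given by \eqref{eq:fold}, since $s_{(1,1)}([6])h_6=[5]h_2$. It splits as $[5]=v^{-2}[3]+v^3[2]$, so that $Wh_2\in\PP u_2+\PP u_1$.
\end{example}

\section{Positivity of wall functions}
\label{sec:walls}

We keep the assumptions of Section~\ref{sec:collisions}. Fix $K\geq1$, and work modulo terms of degree greater than $K$.

\begin{lemma}
\label{lem:sorting}
Consider a finite product of basic factors whose exponents lie in a plane on which $\omega$ is nondegenerate. It equals a product of basic factors with exponents $\gamma^1,\gamma^2,\dots$ in the same plane, such that $\omega(\gamma^s,\gamma^t)\geq0$ for $s<t$.
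\end{lemma}

\begin{proof}
Discard the factors whose exponents have degree greater than $K$. Call a pair of positions $s<t$ an \emph{inversion} if $\omega(\gamma^s,\gamma^t)<0$. Let $\iota_j$ be the number of inversions with $\gamma^s+\gamma^t$ of degree $j$.

The sign of $\omega$ orders the rays of the exponents linearly. So if there is an inversion, there is one formed by adjacent factors; let it have degree $j$. Rewrite this pair by Proposition~\ref{pr:closed}(2). Then $\iota_j$ drops by one. The new factors have exponents of degree at least $j$, so every new inversion has degree greater than $j$. Hence $(\iota_2,\dots,\iota_{2K})$ decreases lexicographically, and the process stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We show by induction on $K$ that every $f_\theta$ is a product of basic factors up to degree $K$. By Proposition~\ref{pr:closed}(1), this is enough.

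Let $\theta\in\gamma^\perp$ be generic, and consider the ray $\theta+t\tB\gamma$, $t\geq0$, which lies in $\gamma^\perp$. For large $t$ it meets only incoming walls, so there the function is basic or equal to $1$. As $t$ decreases, consistency allows the function to change only at the finitely many points where the ray crosses another hyperplane $\beta^\perp$, with $\beta$ of degree at most $K$. Consider such a point. Since $\theta$ is generic, the directions of all walls through this point lie in the plane spanned by $\gamma$ and $\beta$. Also $\omega(\beta,\gamma)\neq0$, because the crossing is transversal.

Near this point, the subspace $\gamma^\perp\cap\beta^\perp$ divides the hyperplane of each such direction $\gamma'$ into two halves. Call them the incoming half and the outgoing half, according as they lie on the side of $\tB\gamma'$ or of $-\tB\gamma'$. There are two ways to go around $\gamma^\perp\cap\beta^\perp$, from the region where all the $\langle\gamma',\cdot\rangle$ are positive to the opposite region. One crosses the incoming halves, in an order with $\omega(\gamma^s,\gamma^t)<0$ for $s<t$. The other crosses the outgoing halves in the reverse order. By consistency, the two products are equal.

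The function on the incoming half of $\gamma^\perp$ is already known to be a product of basic factors up to degree $K$. The other incoming functions are such products up to degree $K-1$. Replacing them by these products changes only central terms of degree $K$, in directions other than $\gamma$. This does not affect the outgoing function in direction $\gamma$. By Lemma~\ref{lem:sorting} and the uniqueness of ordered factorizations, that function is a product of basic factors. After finitely many steps we reach $f_\theta$.
\end{proof}

\section{Quantum theta bases}
\label{sec:bases}

\subsection{Cluster chambers}
Let $(\Lambda,\tB)$ be arbitrary for the moment, and write $[x]_+=\max(x,0)$. A seed $t$ with exchange matrix $(b^t_{jk})$ has $g$-vectors $g^1,\dots,g^m\in\ZZ^m$ and $c$-vectors $c^1,\dots,c^n\in\ZZ^n$. By \cite{nz,ghkk}, each $c^k$ has a sign $\sigma=\pm1$ with $\sigma c^k\in\ZZ^n_{\geq0}$, and
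$$\langle c^k,g^j\rangle=d_k\delta_{kj},\qquad\tB c^k=\sum_jb^t_{jk}g^j .$$
The mutation in direction $k$ replaces $g^k$ by $g'=-g^k+\sum_j[-\sigma b^t_{jk}]_+g^j$. It replaces $c^k$ by $-c^k$, and each other $c^j$ by $c^j+[\sigma b^t_{kj}]_+c^k$.

Put $f=E^1(h_{d_k};\sigma c^k)$. By \eqref{eq:commutation}, $f$ commutes with $X^{g^j}$ for $j\neq k$, and
\begin{equation}
\label{eq:exchange}
f^\sigma X^{g'}f^{-\sigma}=X^{g'}+X^{g'+\sigma\tB c^k}.
\end{equation}
This is the exchange relation of \cite[Proposition~4.9]{bz}. Let $F_t$ be the product of the factors $f^\sigma$ along a mutation sequence leading to $t$. By induction, the toric frame of $t$ is
\begin{equation}
\label{eq:frame}
M_t(a_1,\dots,a_m)=F_t\,X^{a_1g^1+\cdots+a_mg^m}\,F_t^{-1}
\end{equation}
(this decomposition of mutations goes back to \cite{fg}). So the Laurent coefficients of an element $x$ in the cluster of $t$ are the coefficients of $F_t^{-1}xF_t$.

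Let $\UU$ be the quantum upper cluster algebra \cite[Section~5]{bz}. Recall that a \emph{green-to-red sequence} is a mutation sequence leading to a seed all of whose $c$-vectors are negative.

\begin{theorem}
\label{th:basis}
Suppose that $(\Lambda,\tB)$ is admissible.
\begin{enumerate}
\item Every quantum cluster monomial is a theta function. Every theta function has coefficients in $\PP$ in every cluster.
\item If there is a green-to-red sequence, then the $\vartheta_g$ form a bar-invariant $\ZZ[v^{\pm1}]$-basis of $\UU$ with structure constants in $\PP$. At $v=1$ it specializes to the classical theta basis.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{th:main}, the transports and theta functions are defined over $\ZZ[v^{\pm1}]$. Setting $v=1$ gives a consistent classical diagram with the incoming walls of \cite{ghkk}, so we recover the diagram and the theta functions of that paper. A nonzero element of $\PP$ does not vanish at $v=1$. Hence $\vartheta_{g,\theta}$ involves exactly the same monomials as its classical limit, and the two diagrams have the same chambers.

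(1) By \cite{ghkk}, the cone $C_t=\{\theta:\langle c^k,\theta\rangle\geq0\text{ for all }k\}$ is a chamber, and for $g$ and $\theta$ in $C_t$ the classical theta function is a single monomial. Thus $\vartheta_{g,\theta}=X^g$. The transport of $X^{g'}$ into $C_t$ across the $k$th facet is positive and bar-invariant, and it agrees with the right side of \eqref{eq:exchange} at $v=1$. So it equals that right side, and the function on this facet is $f$. It follows that $x\mapsto F_t^{-1}xF_t$ is the transport from the initial chamber to $C_t$. Now (1) follows from \eqref{eq:frame}, (T1) and Theorem~\ref{th:main}.

(2) Order the exponents by letting $g'\preceq g$ when $g'\in g+\tB\ZZ^n_{\geq0}$. We use the following classical facts, valid when there is a green-to-red sequence \cite{ghkk,qin}. The theta functions form a $\ZZ$-basis of the upper cluster algebra. Each of them has a largest exponent $g$ and a smallest exponent, and the smallest exponents are pairwise distinct.

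By positivity, each $\vartheta_g$ is a Laurent polynomial in every cluster, so it lies in $\UU$. Let $x\in\UU$, and write it as a formal sum $\sum a_g\vartheta_g$ with $a_g\in\ZZ[v^{\pm1}]$. Let $\Sigma$ be the finite set of exponents lying between two exponents of $x$. By the facts above, $x|_{v=1}$ is a combination of classical theta functions supported in $\Sigma$. Subtract the same combination of the $\vartheta_g$, and divide by $v-1$. The result is again an element of $\UU$ supported in $\Sigma$. Repeating this, we see that for $g\notin\Sigma$ the coefficient $a_g$ is divisible by every power of $v-1$. Hence it is zero, and the sum is finite.
\end{proof}

\subsection{Double Bruhat cells and greedy bases}

\begin{corollary}
\label{cor:bruhat}
Let $G$ be a simply connected simple group of any type. Over $\QQ(q^{1/2})$, every quantum double Bruhat cell of $G$ has a basis that contains all cluster monomials, and whose Laurent coefficients and structure constants lie in $\PP$.
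\end{corollary}

\begin{proof}
By \cite{gy}, the cell is the quantum upper cluster algebra of the compatible pair in \cite[Theorem~8.3]{bz}. The symmetrizers of that pair have ratio $1$, $2$ or $3$. A green-to-red sequence exists by \cite{sw}.
\end{proof}

Let $\mathcal{A}(b,c)$ be the rank two algebra of \cite[Example~5.3]{bz}. It has a \emph{quantum greedy basis} $\{X[a_1,a_2]\}$, constructed in \cite{llrz1,llrz2}. An element is called positive if its coefficients in every cluster lie in $\PP$. It is indecomposable if it is not a sum of two nonzero positive elements.

\begin{corollary}
\label{cor:greedy}
If one of $b,c$ divides the other, then the quantum greedy elements are indecomposable positive elements, and their structure constants lie in $\PP$.
\end{corollary}

\begin{proof}
Here $(d_1,d_2)=(c,b)$ and $d_1b_{12}=bc$, so condition (c) holds. The seed is acyclic, so it has a green-to-red sequence, and $\mathcal{A}(b,c)=\UU$ by \cite[Theorem~7.5]{bz}. By \cite{llrz2}, $X[a_1,a_2]$ is the unique element of $\mathcal{A}(b,c)$ whose coefficient at $X^{(-a_1,-a_2)}$ is $1$ and whose support lies in a certain explicit region. This region contains the support of the classical greedy element. The classical greedy elements are the classical theta functions \cite{haiku}. The corresponding $\vartheta_g$ has the same support. Its coefficient at $X^{(-a_1,-a_2)}$ is positive, bar-invariant and equal to $1$ at $v=1$, so it is $1$. Hence $\vartheta_g=X[a_1,a_2]$. A decomposition into positive elements would specialize to a decomposition of the classical greedy element, which is impossible by \cite{llz}.
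\end{proof}

The next proposition puts the counterexamples of \cite{llrz1,cfm,nak} in a general form. It shows that the divisibility hypothesis in rank two is sharp.

\begin{proposition}
\label{pr:negative}
Suppose that $b_{ij}\neq0$, and that neither of $d_i,d_j$ divides the other. Then some $\vartheta_g$ has a coefficient outside $\PP$.
\end{proposition}

\begin{proof}
We may assume $\omega(\alpha_i,\alpha_j)=-w<0$. Put $\gamma=\alpha_i+\alpha_j$ and $\delta=\gcd(d_i,d_j)$. By consistency, on the half of $\gamma^\perp$ where $\langle\alpha_i,\cdot\rangle>0$, the coefficient of $Y^\gamma$ in the wall function is $h_{d_i}h_{d_j}/h_w$.

Choose $g$ with $\langle\gamma,g\rangle=-\delta$ and $\langle\alpha_i,g\rangle>w$. Consider a broken line for $g$ with last exponent $g+\tB\gamma$, ending in the initial chamber. All its exponents pair positively with $\alpha_i$, so it never meets $\alpha_i^\perp$. Hence it bends exactly once, on $\gamma^\perp$, and there is exactly one such line. Up to a power of $v$, its coefficient is
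$$\frac{(1-q^w)(1-q^\delta)}{(1-q^{d_i})(1-q^{d_j})}=1-q^\delta+\cdots .$$
\end{proof}

\section{Cluster monomials for general symmetrizers}
\label{sec:monomials}

The obstruction in Proposition~\ref{pr:negative} need not affect cluster monomials. Assume $B\neq0$, and put
$$e=\gcd\{d_ib_{ij}:1\leq i,j\leq n\},\qquad\ell_i=\lcm(d_i,e).$$
These numbers do not change under mutations.

\begin{theorem}
\label{th:laurent}
Suppose that $\ell_1,\dots,\ell_n$ are totally ordered by divisibility, and that $\max\ell_i/\min\ell_i$ is a prime power or a product of two primes. Then every quantum cluster monomial has coefficients in $\PP$ in every cluster.
\end{theorem}

The hypothesis holds for all admissible pairs. It also holds for arbitrary $d_1,\dots,d_n$ as soon as their least common multiple divides $e$.

\begin{proof}
We may assume that the cluster monomial belongs to the initial seed, so that it is $X^g$ with $g_1,\dots,g_n\geq0$. Let $\tau$ be the automorphism $Y^\gamma\mapsto v^{2\langle\gamma,g\rangle}Y^\gamma$. By \eqref{eq:frame}, we must show that $\tau(F_t)^{-1}F_t$ has coefficients in $\PP$ for every seed $t$.

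Put $a_i=\ell_i/d_i$, and replace each index $i$ by $a_i$ copies $(i,s)$, $0\leq s<a_i$. The integer matrix $B^\sharp$ with entries $b^\sharp_{(i,s),(j,s')}=b_{ij}/a_i$ has symmetrizers $\ell_i$. With principal coefficients it is part of an admissible compatible pair. Its form $\omega^\sharp$ is the pullback of $\omega$ under the map $\alpha_{(i,s)}\mapsto\alpha_i$. So there is an algebra homomorphism $\phi$ with
$$\phi(Y^{\alpha_{(i,s)}})=v^{d_i(2s+1-a_i)}\,Y^{\alpha_i}.$$

In the mutation sequence leading to $t$, replace each mutation at $k$ by the commuting mutations at all copies of $k$. Let $F^\sharp$ be the resulting product. The mutation rules show by induction that three properties hold after each step.
\begin{itemize}
\item The exchange matrix is obtained from the current $B$ by the same rule as $B^\sharp$.
\item The $c$-vector of $(j,s)$ maps to $c^j$.
\item This $c$-vector is $\pm\alpha_{(j,s)}$ plus a vector invariant under all permutations of copies. The sign and the invariant vector do not depend on $s$.
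\end{itemize}
Thus $F^\sharp$ is invariant under permutations of copies. Also, $\phi$ takes the product of the factors of one step to $E^1([a_k]_{d_k}h_{\ell_k};\sigma c^k)^\sigma$. By \eqref{eq:refine}, $\phi(F^\sharp)=F_t$.

For each $(i,s)$, write $s+g_i=s'+a_i\,g^\sharp_{(i,s')}$ with $0\leq s'<a_i$. This defines integers $g^\sharp_{(i,s')}\geq0$ and a permutation $\rho:(i,s)\mapsto(i,s')$ of copies. Let $\tau^\sharp$ be the analogue of $\tau$ for $g^\sharp$. Then $\tau\phi=\phi\tau^\sharp\rho$, and therefore
$$\tau(F_t)^{-1}F_t=\phi\bigl(\tau^\sharp(F^\sharp)^{-1}F^\sharp\bigr).$$
The right side has coefficients in $\PP$, by Theorem~\ref{th:basis}(1) applied to the cluster monomial $X^{g^\sharp}$.
\end{proof}

\section{Appendix: thin representations of bipartite quivers}
\label{sec:appendix}

We prove Proposition~\ref{pr:two-walls}. The use of thin representations follows the abelianization idea of \cite{mps,rsw}. Replacing $v^\ell$ by $v$, we may assume $\ell=1$.

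For a finite set $I=I_1\sqcup I_2$, consider the quiver with $w$ arrows from each vertex of $I_1$ to each vertex of $I_2$. Let $R_I$ be the space of its complex representations of dimension one at every vertex. The torus $T_I=(\CC^*)^I$ acts on $R_I$, and so does the group $S_I$ of permutations of $I$ that preserve $I_1$ and $I_2$. The \emph{slope} of a nonempty subset $J\subset I$ is $|J_1|/|J|$. Let $R_I^{ss}$ be the set of representations with no subrepresentation of larger slope. Put
$$A_I=H^*_{T_I}(R_I,\QQ)=\QQ[x_i:i\in I],\qquad H_I=H^*_{T_I}(R_I^{ss},\QQ).$$
In both spaces we add $|I|-w|I_1||I_2|$ to the cohomological degree, and we record the degree by a power of $v$. We use two known results.

\smallskip\noindent\emph{The Harder--Narasimhan decomposition.}
The strata of $R_I$ are indexed by the ordered set partitions $(J^1,J^2,\dots)$ of $I$ with strictly decreasing slopes. Such a stratum is a vector bundle over $\prod_sR^{ss}_{J^s}$, and has codimension $w\sum_{s<t}|J^s_1||J^t_2|$. The stratification is equivariantly perfect \cite{kirwan}, and $S_I$ permutes the strata. So there is an isomorphism of graded $S_I$-modules
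\begin{equation}
\label{eq:hn}
A_I\cong\bigoplus_{(J^1,J^2,\dots)}v^{\,w\sum_{s<t}(|J^s_1||J^t_2|-|J^t_1||J^s_2|)}\ \bigotimes_sH_{J^s}.
\end{equation}

\smallskip\noindent\emph{The integrality theorem.}
The Euler form of our quiver is symmetric on the dimension vectors of a fixed slope. Hence \cite[Theorems~A and~C, and Section~6]{dmein} apply, with zero potential. For disjoint subsets $J,J'$ of the same slope, they give the following. The Hall product $H_J\otimes H_{J'}\to H_{J\sqcup J'}$ respects the perverse filtration. On the associated graded spaces, it is commutative up to the sign $(-1)^{w|J_1||J'_2|}$. It is freely generated, subject to this commutation rule, by the spaces
$$M_J\otimes\QQ\Bigl[\,\sum_{i\in J}x_i\Bigr],$$
where $M_J\subset H_J$ is the first step of the filtration. The space $M_J$ is finite-dimensional; it is the intersection cohomology of the moduli space if stable points exist, and is zero otherwise.

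The filtration and the product are canonical, so they commute with relabelings of the vertices. For subsets of the same slope,
$$w|J_1||J'_2|\equiv(w|J_1||J_2|)\,(w|J'_1||J'_2|)\pmod2 .$$
So if we give $M_J$ the parity $w|J_1||J_2|$, the commutation rule is the usual rule for super vector spaces. We obtain an isomorphism of graded $S_I$-modules
\begin{equation}
\label{eq:pbw}
H_I\cong\bigoplus_\pi\ \bigotimes_{J\in\pi}\bigl(M_J\otimes\QQ[u]\bigr),
\end{equation}
where $u$ has degree $2$, and $\pi$ runs over the unordered partitions of $I$ into blocks of the same slope as $I$.

\begin{proof}[Proof of Proposition~\ref{pr:two-walls}]
Let $V$ and $V'$ be super vector spaces of pure parities $\varepsilon$ and $\varepsilon'$, with characters $z_1+\cdots+z_a$ and $z'_1+\cdots+z'_{a'}$. For a graded $S_I$-module $R$ with $|I_1|=k$ and $|I_2|=k'$, let $\chi(R)$ be the ordinary character of
$$\bigl(R\otimes V^{\otimes k}\otimes V'^{\otimes k'}\bigr)^{S_I},$$
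where permutations act with the usual signs. By \eqref{eq:commutation},
$$\sum_{k,k'}\chi(A_I)\,Y^{k\gamma+k'\gamma'}$$
is the left side of \eqref{eq:two-walls}.

The map $\chi$ takes induced modules to products. So, by \eqref{eq:hn} and \eqref{eq:commutation}, this series is the product, in increasing order of slope, of the series $\sum\chi(H_I)Y^{k\gamma+k'\gamma'}$ of each fixed slope. By \eqref{eq:pbw}, the series of a given slope is the character of a super symmetric algebra. Its generators with exponent $k\gamma+k'\gamma'$ have parity $wkk'+\varepsilon k+\varepsilon'k'$. Their character is
$$\chi(M_I)/(1-v^2)=W_{k,k'}\,h_1,\qquad\text{where }W_{k,k'}=v^{-1}\chi(M_I).$$
This is \eqref{eq:two-walls}. By Schur--Weyl duality, $W_{k,k'}$ is a $\PP$-linear combination of the $s_\lambda(z)s_\mu(z')$ with $|\lambda|=k$ and $|\mu|=k'$. Finally, if $kk'=0$, then $M_I$ is zero unless $I$ is a single vertex, which gives the two extreme factors.
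\end{proof}

\begin{thebibliography}{99}

\bibitem{andrews}
G.~E.~Andrews, The Friedman--Joichi--Stanton monotonicity conjecture at primes, \textsl{DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} \textbf{64} (2004).

\bibitem{bz}
A.~Berenstein and A.~Zelevinsky, Quantum cluster algebras, \textsl{Adv. Math.} \textbf{195} (2005), 405--455.

\bibitem{cps}
M.~Carl, M.~Pumperla and B.~Siebert, A tropical view on Landau--Ginzburg models, \textsl{Acta Math. Sin. (Engl. Ser.)} \textbf{40} (2024).

\bibitem{cfm}
M.-W.~Cheung, J.~B.~Fr\'ias-Medina and T.~Magee, Quantization of deformed cluster Poisson varieties, \textsl{Algebr. Represent. Theory} \textbf{27} (2024).

\bibitem{haiku}
M.-W.~Cheung, M.~Gross, G.~Muller, G.~Musiker, D.~Rupel, S.~Stella and H.~Williams, The greedy basis equals the theta basis: a rank two haiku, \textsl{J. Combin. Theory Ser. A} \textbf{145} (2017), 150--171.

\bibitem{dav}
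B.~Davison, Positivity for quantum cluster algebras, \textsl{Ann. of Math.} \textbf{187} (2018), 157--219.

\bibitem{dman}
B.~Davison and T.~Mandel, Strong positivity for quantum theta bases of quantum cluster algebras, \textsl{Invent. Math.} \textbf{226} (2021), 725--843.

\bibitem{dmein}
B.~Davison and S.~Meinhardt, Cohomological Donaldson--Thomas theory of a quiver with potential, and quantum enveloping algebras, \textsl{Invent. Math.} \textbf{221} (2020), 777--871.

\bibitem{fg}
V.~V.~Fock and A.~B.~Goncharov, Cluster ensembles, quantization and the dilogarithm, \textsl{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009), 865--930.

\bibitem{fz}
S.~Fomin and A.~Zelevinsky, Cluster algebras I: Foundations, \textsl{J. Amer. Math. Soc.} \textbf{15} (2002), 497--529.

\bibitem{gy}
K.~R.~Goodearl and M.~T.~Yakimov, The Berenstein--Zelevinsky quantum cluster algebra conjecture, \textsl{J. Eur. Math. Soc.} \textbf{22} (2020), 2453--2509.

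\bibitem{ghkk}
M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, Canonical bases for cluster algebras, \textsl{J. Amer. Math. Soc.} \textbf{31} (2018), 497--608.

\bibitem{haiman}
M.~Haiman, Conjectures on the quotient ring by diagonal invariants, \textsl{J. Algebraic Combin.} \textbf{3} (1994), 17--76.

\bibitem{huang}
M.~Huang, Positivity for quantum cluster algebras from unpunctured orbifolds, \textsl{Trans. Amer. Math. Soc.} \textbf{376} (2023).

\bibitem{kirwan}
F.~Kirwan, \textsl{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{ks}
M.~Kontsevich and Y.~Soibelman, Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry, \textsl{in:} Homological mirror symmetry and tropical geometry, Springer, 2014, 197--308.

\bibitem{llrz1}
K.~Lee, L.~Li, D.~Rupel and A.~Zelevinsky, Greedy bases in rank 2 quantum cluster algebras, \textsl{Proc. Natl. Acad. Sci. USA} \textbf{111} (2014), 9712--9716.

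\bibitem{llrz2}
K.~Lee, L.~Li, D.~Rupel and A.~Zelevinsky, The existence of greedy bases in rank 2 quantum cluster algebras, \textsl{Adv. Math.} \textbf{300} (2016), 360--389.

\bibitem{llz}
K.~Lee, L.~Li and A.~Zelevinsky, Greedy elements in rank 2 cluster algebras, \textsl{Selecta Math.} \textbf{20} (2014), 57--82.

\bibitem{mandel}
T.~Mandel, Scattering diagrams, theta functions, and refined tropical curve counts, \textsl{J. Lond. Math. Soc.} \textbf{104} (2021).

\bibitem{mps}
J.~Manschot, B.~Pioline and A.~Sen, Wall crossing from Boltzmann black hole halos, \textsl{J. High Energy Phys.} 2011, no.~7, 059.

\bibitem{nak}
T.~Nakanishi, Pentagon relation in quantum cluster scattering diagrams, preprint, 2022.

\bibitem{nz}
T.~Nakanishi and A.~Zelevinsky, On tropical dualities in cluster algebras, \textsl{Contemp. Math.} \textbf{565} (2012), 217--226.

\bibitem{qin}
F.~Qin, Bases for upper cluster algebras and tropical points, \texttt{arXiv:1902.09507}.

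\bibitem{rsw}
M.~Reineke, J.~Stoppa and T.~Weist, MPS degeneration formula for quiver moduli and refined GW/Kronecker correspondence, \textsl{Geom. Topol.} \textbf{16} (2012), 2097--2134.

\bibitem{rupel}
D.~Rupel, Proof of the Kontsevich non-commutative cluster positivity conjecture, \textsl{C. R. Math. Acad. Sci. Paris} \textbf{350} (2012), 929--932.

\bibitem{sw}
L.~Shen and D.~Weng, Cluster structures on double Bott--Samelson cells, \textsl{Forum Math. Sigma} \textbf{9} (2021), e66.

\bibitem{tang}
Q.~Tang, Quantum Laurent positivity in rank three, \texttt{arXiv:2609.30387}.

\end{thebibliography}

\end{document}
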